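\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\cA{\mathcal A}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cW{\mathcal W}
\def\fa{\mathfrak a}
\def\fg{\mathfrak g}
\def\fn{\mathfrak n}
\def\fp{\mathfrak p}
\def\fs{\mathfrak s}
\def\ve{\varepsilon}
\def\vf{\varphi}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Hom}{\operatorname{Hom}}
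\newcommand{\End}{\operatorname{End}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\title[$L^2$-cohomology of orbifolds]
{On the $L^2$-cohomology of flat bundles over geometrically finite orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Hodge theorem for all geometrically finite quotients of the real, complex, quaternionic, and octonionic hyperbolic spaces. It covers all degrees, arbitrary cusps, and coefficients in any finite-dimensional representation of the ambient Lie group. We deduce a Matsushima formula for groups of infinite covolume, together with vanishing and rigidity theorems.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Over a closed manifold, the kernel of the Hodge-Laplacian is a topological invariant. Over a geometrically finite orbifold, Ballmann and Polymerakis \cite{BP} control the essential spectrum by the spectrum of the universal covering. For hyperbolic orbifolds, it follows that the kernel is finite-dimensional outside the middle degrees, but this does not say what the kernel is. We identify it in terms of the fundamental group and its cusp subgroups.

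Let $X$ be a complete and simply connected Riemannian manifold of dimension $m\ge2$ with sectional curvature in $[-b^2,-a^2]$, where $0<a\le b$. Let $\Gamma$ act on $X$ properly discontinuously by isometries, with orientation character $o$, and put $O=\Gamma\backslash X$. Write $X_c=X\cup X_\iota$ for the compactification by the ideal boundary, $\Omega\subseteq X_\iota$ for the domain of discontinuity, and
\[
 O_c=\Gamma\backslash(X\cup\Omega),\qquad \partial O=\Gamma\backslash\Omega .
\]
Following Bowditch \cite{Bow}, $O$ and $\Gamma$ are \emph{geometrically finite} if $O_c$ has finitely many ends, all of them parabolic. In that case we choose a parabolic point $p\in X_\iota$ for each end and let $\Pi$ be the family of the stabilizers $\Gamma_p$. The relative cohomology of $(\Gamma,\Pi)$ fits into an exact sequence
\[
 \cdots\to H^k(\Gamma,\Pi;E)\to H^k(\Gamma;E)\to\bigoplus\nolimits_pH^k(\Gamma_p;E)\to H^{k+1}(\Gamma,\Pi;E)\to\cdots,
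\]
and similarly for homology. If $O$ is convex cocompact, then $\Pi$ is empty.

We call $O$ \emph{hyperbolic} if $X=G/K$ is the symmetric space of a connected, simple, linear Lie group $G$ of real rank one and $\Gamma$ is a discrete subgroup of $G$. Our coefficients are
\[
 E=F\otimes V,
\]
where $V\ne0$ is a unitary representation of $\Gamma$ on a separable Hilbert space. In the hyperbolic case, $F$ is any irreducible finite-dimensional complex representation of $G$. Otherwise $F=\C$. We also write $E$ for the associated flat bundle over $O$. We denote by $\cH^k(O,E)$ the space of square-integrable harmonic $k$-forms with values in $E$, and by $H^k_{(2)}(O,E)$ the unreduced $L^2$-cohomology.

\subsection{Main results}

If $O$ is hyperbolic and $m$ is odd, then $X$ is a real hyperbolic space. We then say that $p$ has \emph{maximal rank} if $\Gamma_p$ acts cocompactly on horospheres about $p$, and write $\bigoplus_{\max}$ for a sum over these $p$. By $F^\theta$ we mean the twist of $F$ by the Cartan involution.

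\begin{theo}\label{hodge}
Let $O$ be a geometrically finite hyperbolic orbifold, and let $\dim V<\infty$.
\begin{enumerate}
\item Outside the middle degrees,
\[
 \cH^k(O,E)\cong
 \begin{cases}
 H^k(O_c,\partial O;E)&\text{if $k<(m-1)/2$,}\\
 H^k(\Gamma,\Pi;E)&\text{if $k>(m+1)/2$.}
 \end{cases}
\]
\item If $m=2q$, then the natural map $\cH^q(O,E)\to H^q(\Gamma;E)$ has image
\[
 \ker\Big(H^q(\Gamma;E)\to\bigoplus\nolimits_pH^q(\Gamma_p;E)\Big).
\]
It is injective if $O$ has finite volume, and its kernel has infinite dimension otherwise.
\item If $m=2q+1$ and $F\cong F^\theta$, then
\begin{align*}
 \cH^q(O,E)&\cong\ker\Big(H^q(O_c,\partial O;E)\to\bigoplus\nolimits_{\max}H^q(\Gamma_p;E)\Big),\\
 \cH^{q+1}(O,E)&\cong\coker\Big(\bigoplus\nolimits_{\max}H^q(\Gamma_p;E)\to H^{q+1}(\Gamma,\Pi;E)\Big).
\end{align*}
If $F\not\cong F^\theta$, then $\cH^k(O,E)=0$ for all $k$.
\end{enumerate}
\end{theo}

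There is no condition on the cusps. They may have any rank, their rotational parts may have infinite order, and the nilpotent groups they span need not be invariant under dilations.

The first assertion is a special case of the next theorem, which admits infinite-dimensional coefficients and variable curvature.

\begin{theo}\label{main}
Let $O$ be geometrically finite and $V$ arbitrary. Assume that
\begin{enumerate}
\item $O$ is hyperbolic and $k<(m-1)/2$, or that
\item $F=\C$ and $kb<(m-1-k)a$.
\end{enumerate}
Then
\[
 H^k_{(2)}(O,E)\cong H^k(O_c,\partial O;E)\cong H_{m-k}(\Gamma,\Pi;E\otimes o).
\]
If $\dim V<\infty$, then these spaces are finite-dimensional and isomorphic to $\cH^k(O,E)$, and $\cH^{m-k}(O,E)\cong H^{m-k}(\Gamma,\Pi;E)$.
\end{theo}

\subsection{Discrete groups in rank one}

In the following, $\Gamma\subseteq G$ is geometrically finite. For an irreducible unitary representation $\pi$ of $G$, let $m(\pi,\Gamma,V)$ be its multiplicity as a closed subrepresentation of $\operatorname{Ind}_\Gamma^GV$. For $V=\C$, the latter is $L^2(\Gamma\backslash G)$. Above the middle degrees, Matsushima's formula for cocompact lattices remains true in infinite covolume.

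\begin{coro}\label{matsu}
If $\dim V<\infty$ and $k>(m+1)/2$, then
\[
 H^k(\Gamma,\Pi;F\otimes V)\cong\bigoplus_{\pi}H^k(\fg,K;\pi\otimes F)^{\oplus m(\pi,\Gamma,V)}.
\]
\end{coro}

In particular, the right hand side depends only on the abstract pair $(\Gamma,\Pi)$ and the module $E$. Conversely, the unitary representation theory of $G$ now restricts the topology of its geometrically finite subgroups.

\begin{coro}\label{vanish}
We have $H_k(\Gamma,\Pi;F\otimes V)=0$ in each of the following cases:
\begin{enumerate}
\item the highest weight of $F$ is regular and $k>(m+1)/2$;
\item $G=\Sp(\ell,1)$, $k$ is odd, and $k>3\ell$;
\item $G=\mathrm F_{4(-20)}$ and $k\in\{13,14,15\}$;
\item $F=\C$, $V$ is the regular representation of $\Gamma$, and $k>(m+1)/2$.
\end{enumerate}
In the first three cases, $V$ is an arbitrary unitary representation.
\end{coro}

Because $V$ is arbitrary, some of the rigidity of quaternionic lattices passes to groups of infinite covolume.

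\begin{coro}\label{rigid}
Let $G=\Sp(\ell,1)$ with $\ell\ge2$.
\begin{enumerate}
\item Suppose that $\Gamma$ is convex cocompact and isomorphic to the fundamental group of a closed aspherical manifold of dimension $n>3\ell+1$. Then $n$ is even, $\Gamma$ has Kazhdan's property (T), and $\Gamma$ is locally rigid in $G$.
\item If $\Gamma$ has the Haagerup property, then $H_k(\Gamma,\Pi;V)=0$ for all $k>3\ell+1$ and all finite-dimensional unitary $V$.
\end{enumerate}
\end{coro}

For instance, the fundamental group of a closed real or complex hyperbolic manifold of real dimension greater than $3\ell+1$ is never a convex cocompact subgroup of $\Sp(\ell,1)$.

\begin{exa}
Let $X$ be the complex hyperbolic space of complex dimension $\ell$. Harmonic forms decompose by type, and multiplication with the K\"ahler form preserves harmonicity. By Theorem~\ref{hodge}, $H^k(\Gamma,\Pi;\C)$ therefore has a Hodge decomposition for $k>\ell$. In this range, its dimension $b_k$ is even for odd $k$, and $b_k\ge b_{k+2}$.
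\end{exa}

\subsection{Earlier work and comments}

In finite volume, Theorem~\ref{hodge} goes back to Zucker \cite{Zu}; see also Borel and Casselman \cite{BC}. For real hyperbolic manifolds and trivial coefficients, it is due to Mazzeo \cite{Ma} in the convex cocompact case and to Mazzeo and Phillips \cite{MP} in general. Carron \cite{Ca} put their result into the form of our first assertion. Convex cocompact complex hyperbolic manifolds with trivial coefficients can be treated by the K\"ahler methods of Ohsawa and Takegoshi \cite{OT}.

For convex cocompact groups, Olbrich \cite{Ol} expresses $L^2$-cohomology with coefficients through invariant distributions on the limit set. He relates these distributions to group cohomology for real hyperbolic spaces, and he singles out the other rank one spaces and groups with cusps as desirable extensions. For vanishing theorems in infinite volume which use property (T) or the critical exponent, see Corlette \cite{Co} and Carron and Pedon \cite{CP}. As far as we know, Theorem~\ref{hodge} is new in infinite volume for quaternionic and octonionic orbifolds, even without cusps. It also seems to be new in infinite volume for complex hyperbolic orbifolds with cusps, and for real hyperbolic orbifolds with cusps and non-trivial $F$.

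The second range of degrees in Theorem~\ref{main} is the one in which the Hodge-Laplacian is shown to be Fredholm in \cite[Theorem A]{BP2}. For manifolds of finite volume, compare Yeganefar \cite{Ye}. For $k=m/2-1$, our inequality is the pinching condition that he shows to be sharp for his Hodge theorem. We make no claim for variable curvature outside this range.

Several ingredients of the proof come from elsewhere. Integration along the flow of a Busemann function is a standard tool in $L^p$-cohomology; see Pansu \cite{Pa}. Rumin's complex has been used for the $L^2$- and $L^p$-cohomology of the spaces $X$ themselves \cite{Ju,Pa2,BR}. The differential projections of Section~\ref{sechyp} are a variant of those of Rumin \cite{Ru} and of Calderbank and Diemer \cite{CD}, and Lemma~\ref{weights} is familiar from finite volume \cite{Zu,BC}. The proof of Corollary~\ref{rigid}(2) uses the higher Kazhdan projections of Li, Nowak, and Pooya \cite{LNP}.

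Our point is that these tools yield one bounded homotopy operator, in the full range $k<(m-1)/2$, which respects supports at infinity and descends to the quotient by every parabolic group. This operator handles both $\partial O$ and the cusps, so that we need neither a parametrix nor a classification of cusps.

\subsection{Structure of the article}

Sections~\ref{secpre} and~\ref{secgf} collect background and identify the two topological spaces in Theorem~\ref{main}. In Section~\ref{seccon}, we introduce the homotopy operators and use them to compare growth conditions. The main results follow in Section~\ref{secmain}. The construction of the operators for hyperbolic spaces is postponed to Section~\ref{sechyp}. Appendix~\ref{secodd} treats the middle degrees in odd dimensions.

\section{Preliminaries and terminology}\label{secpre}

\subsection{Forms and $L^2$-cohomology}

Forms on $O$ with values in $E$ are $\Gamma$-invariant forms on $X$ with values in the vector space $E$. We assume that the finitely many elements of $\Gamma$ which act trivially on $X$ also act trivially on $E$. This is no restriction, since passing to their invariants in $E$ changes none of the spaces considered. In the hyperbolic case, let $x_0$ be the point fixed by $K$, let $\fg=\mathfrak k\oplus\fp$, and let $\tau$ be the action on $F$. Fix an inner product on $F$ for which $\tau(K)$ is unitary and $\tau_*(\fp)$ is self-adjoint. The norm of $e\in E$ at $gx_0$ is $|(\tau(g)^{-1}\otimes1)e|$.

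Let $\cW(O)$ be the complex of forms $\alpha$ such that $\alpha$ and its distributional differential $d\alpha$ are locally square-integrable on $O$. The Poincar\'e lemma holds for such forms. Hence they compute $H^*(O;E)=H^*(\Gamma;E)$ and its versions with supports. By definition, $H^*_{(2)}(O,E)$ is the cohomology of
\[
 \cL(O)=\{\alpha\in\cW(O)\mid \alpha,d\alpha\in L^2\}.
\]
Let $\Delta_k=d\delta+\delta d$ on $k$-forms. Since $O$ is complete, $H^k_{(2)}(O,E)\cong\cH^k(O,E)$ whenever $d\cL^{k-1}(O)$ is closed in $L^2$. If $0\notin\spec_{\ess}(\Delta_k,O)$, then $\cH^k(O,E)$ is finite-dimensional, and $d\cL^{k-1}(O)$ and $d\cL^k(O)$ are closed. For $\dim V<\infty$, the Hodge star shows that
\begin{equation}\label{star}
 \cH^{m-k}(O,E)\times\cH^k(O,E^*\otimes o)\to\C,\qquad(\alpha,\beta)\mapsto\int_O\alpha\wedge\beta,
\end{equation}
is a perfect pairing. We use the following results of \cite[Proposition A and Theorem B]{BP}.

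\begin{thm}\label{bp}
Let $A$ be a formally self-adjoint operator of Laplace type on a Riemannian vector bundle of finite rank over a geometrically finite $O$. Assume that its lift to $X$ is bounded from below.
\begin{enumerate}
\item We have $\inf\spec_{\ess}(A,O)\ge\inf\spec(A,X)$.
\item If $\Omega\ne\emptyset$ and the lift of $A$ is invariant under a group of bundle isometries which acts cocompactly on $X$, then $\spec(A,X)\subseteq\spec_{\ess}(A,O)$.
\end{enumerate}
\end{thm}

\subsection{Shadows}

Let $\xi\in X_\iota$, and let $h$ be a Busemann function which decreases towards $\xi$. It is of class $C^2$ \cite{HI}, and its gradient flow $\vf_t$ moves points away from $\xi$ with unit speed. The map $(x,t)\mapsto\vf_t(x)$ extends to a homeomorphism
\begin{equation}\label{prod}
 h^{-1}(0)\times(-\infty,\infty]\to X_c\setminus\{\xi\}.
\end{equation}
For $Z\subseteq X_c$, let $U_r(Z)$ be the open $r$-neighborhood of $Z\cap X$ in $X$. The \emph{shadow} of $Z$ is
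\[
 \sh Z=U_1\Big(\bigcup\nolimits_{t\ge0}\vf_t(U_1(Z))\Big).
\]

\begin{lem}\label{shadow}
\begin{enumerate}
\item If $Z$ is relatively compact in $X_c\setminus\{\xi\}$, then so is $\sh Z$.
\item Any neighborhood of a point $\zeta\in X_\iota\setminus\{\xi\}$ contains the shadow of a smaller neighborhood of $\zeta$.
\end{enumerate}
\end{lem}

\begin{proof}
Both assertions hold for the operation $Z\mapsto U_1(Z)$, because sequences at bounded distance have the same limits in $X_\iota$. They hold for $Z\mapsto\bigcup_{t\ge0}\vf_t(Z\cap X)$ by \eqref{prod}. Now compose.
\end{proof}

\subsection{Relative Lie algebra cohomology}

In this subsection $O$ is hyperbolic, and $\pi$ runs over the irreducible unitary representations of $G$. The next lemma is standard.

\begin{lem}\label{gk}
\begin{enumerate}
\item We have $\cH^k(O,E)\cong\bigoplus_\pi\Hom_G(\pi,\operatorname{Ind}_\Gamma^GV)\otimes H^k(\fg,K;\pi\otimes F)$.
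\item If $H^k(\fg,K;\pi\otimes F)=0$ for all $\pi$, then $H^k_{(2)}(O,E)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The square-integrable $k$-forms are $(\operatorname{Ind}_\Gamma^GV\otimes\Lambda^k\fp^*\otimes F)^K$. By Kuga's lemma, the Laplacian acts on $(\pi\otimes\Lambda^k\fp^*\otimes F)^K$ by a scalar $c(\pi)$, which is non-negative if this space is non-zero. The space equals $H^k(\fg,K;\pi\otimes F)$ if $c(\pi)=0$, and the cohomology vanishes otherwise. Only finitely many $\pi$ have non-zero cohomology \cite[Chapters I and II]{BW}. Decomposing $\operatorname{Ind}_\Gamma^GV$ as a direct integral gives (1).

The heat kernel of $\Delta_k$ on $X$ at time one is integrable on $G$. It defines an element of the $C^*$-algebra $C^*(G)\otimes\End(\Lambda^k\fp^*\otimes F)$ which acts as $e^{-\Delta_k}$ in every unitary representation. Its norm is attained in an irreducible representation and is therefore less than one under the hypothesis of (2). Then $\Delta_k$ is invertible over $O$, and a closed $\alpha\in L^2$ equals $d\delta\Delta_k^{-1}\alpha$.
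\end{proof}

\begin{prop}\label{vz}
We have $H^j(\fg,K;\pi\otimes F)=0$ for all $\pi$ if
\begin{enumerate}
\item the highest weight of $F$ is regular and $j<(m-1)/2$; or
\item $G=\Sp(\ell,1)$, $j$ is odd, and $j<\ell$; or
\item $G=\mathrm F_{4(-20)}$ and $1\le j\le3$; or
\item $F\not\cong F^\theta$.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (4) is \cite[II.6.12]{BW}. The others are read off from the classification of Vogan and Zuckerman \cite{VZ}, as follows. A representation with non-zero cohomology is attached to the centralizer $L$ of a torus in $K$, and an extremal weight of $F$ is orthogonal to the roots of $L$. Let $X_L$ be the symmetric space of $L$. The cohomology is that of the compact dual of $X_L$, shifted up by $(m-\dim X_L)/2$.

In case (1), $L$ has no roots, so $\dim X_L\le1$. In case (2), $X_L$ is a quaternionic or complex hyperbolic space of dimension at most $\ell$ over its field, possibly a point. Its compact dual has cohomology in even degrees only, and the shift is even or at least $\ell$, respectively. In case (3), either $X_L=X$, which contributes in the degrees $0,8,16$, or $\dim X_L\le8$.
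\end{proof}

\section{Geometrically finite orbifolds}\label{secgf}

From now on, $O$ is geometrically finite.

\subsection{Parabolic ends}

For each of the chosen parabolic points $p$, the group $\Gamma_p$ preserves the horospheres about $p$. Put
\[
 O_p=\Gamma_p\backslash X,\qquad O_{p,c}=\Gamma_p\backslash(X_c\setminus\{p\})=\Sigma_p\times(-\infty,\infty],
\]
where $\Sigma_p$ is the quotient of a horosphere and we use \eqref{prod} with $\xi=p$. By the definition of parabolic ends \cite{Bow}, there are compact sets $C\subseteq O_c$ and $C_p\subseteq O_{p,c}$ such that the natural projections identify
\begin{equation}\label{ends}
 O_c\setminus C=\bigsqcup\nolimits_p(O_{p,c}\setminus C_p).
\end{equation}
After enlarging these sets, we may assume that $C_p=Z_p\times[t_p,\infty]$ and that the identification extends to neighborhoods of the closures of the two sides.

We need two further facts. The volume of $O$ is finite if and only if $\Omega=\emptyset$, and $\Gamma$ is finitely generated \cite{Bow}. If $O$ is a manifold, then it is the interior of a compact manifold with boundary \cite{BK}. In the hyperbolic case, Selberg's lemma therefore provides a subgroup of finite index in $\Gamma$ with a finite classifying space.

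\subsection{Relative homology}

\begin{lem}\label{dual}
For all $j$, we have $H^j(O_c,\partial O;E)\cong H_{m-j}(\Gamma,\Pi;E\otimes o)$. Under this isomorphism and Poincar\'e duality, the map $H^j_c(O;E)\to H^j(O_c,\partial O;E)$ becomes $H_{m-j}(\Gamma;E\otimes o)\to H_{m-j}(\Gamma,\Pi;E\otimes o)$.
\end{lem}

\begin{proof}
Both $O_{p,c}$ and $\partial O_p\cup C_p$ deformation retract onto $\partial O_p=\Sigma_p\times\{\infty\}$. Hence $H^*(O_{p,c},\partial O_p\cup C_p;E)=0$, and excision gives $H^*(O_c,\partial O\cup C;E)=0$. Therefore
\begin{align*}
 H^j(O_c,\partial O;E)&\cong H^j(\partial O\cup C,\partial O;E)\\
 &=H^j_c(C\cap O;E)\cong H_{m-j}(O,O\setminus C;E\otimes o).
\end{align*}
The last step is Poincar\'e--Lefschetz duality, which holds for orbifolds since the coefficients are complex vector spaces. Finally, $O_p\setminus C_p$ and $O_p$ both deformation retract onto $\{h\le t_p-1\}$. Thus $O\setminus C\to O$ induces the map $\bigoplus_pH_*(\Gamma_p)\to H_*(\Gamma)$, and the homology of $(O,O\setminus C)$ is that of $(\Gamma,\Pi)$. The compatibility is the naturality of the duality.
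\end{proof}

\section{Contractions and cutoff functions}\label{seccon}

We compare $\cL(O)$ with a topological complex through the inclusions
\begin{equation}\label{incl}
 \cL(O)\subseteq\cL_{\loc}(O)\supseteq\cA(O).
\end{equation}
Here $\cL_{\loc}(O)$ consists of the $\alpha\in\cW(O)$ such that $\alpha$ and $d\alpha$ are square-integrable over $Z\cap O$ for every compact $Z\subseteq O_c$. The complex $\cA(O)$ consists of the $\alpha\in\cW(O)$ which vanish in a neighborhood of $\partial O$. It computes $H^*(O_c,\partial O;E)$. Neither complex restricts growth along the ends of $O_c$.

\subsection{Contractions}

A \emph{model} is a pair $(\xi,P)$, where either $\xi\in X_\iota$ and $P$ is the trivial group, or $\xi=p$ and $P=\Gamma_p$. We define $\cL_{\loc}(P\backslash X)$ as above, using the compact subsets of $P\backslash(X_c\setminus\{\xi\})$. Shadows are taken with respect to $\xi$ and descend to the quotient by $P$.

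\begin{dfn}
We call $E$ \emph{$k$-contractible} if, for each model, there are linear operators $\Phi_t$ and $B_t$, $t\ge0$, of degrees $0$ and $-1$ on the locally square-integrable forms on $P\backslash X$ with the following properties.
\begin{enumerate}
\item[(C1)] $\alpha-\Phi_t\alpha=dB_t\alpha+B_td\alpha$ for all $\alpha\in\cW(P\backslash X)$.
\item[(C2)] If $U$ is open and $\alpha$ vanishes on $\sh U$, then $\Phi_t\alpha$ and $B_t\alpha$ vanish on $U$.
\item[(C3)] The operators are bounded on $L^2(P\backslash X)$. As $t\to\infty$, we have $\|\Phi_t\|\to0$ in degrees $\le k$, and $B_t$ converges in operator norm to an operator $B$ in degrees $\le k+1$.
\end{enumerate}
\end{dfn}

Suppose that $\alpha$ is square-integrable over each compact subset of $P\backslash(X_c\setminus\{\xi\})$, and that $U$ is open and relatively compact there. By (C2), the values of $\Phi_t\alpha$ and $B_t\alpha$ on $U$ do not change if we multiply $\alpha$ by the characteristic function of $\sh U$. The product is in $L^2$, by Lemma~\ref{shadow}(1). Hence, in the degrees of (C3), $\Phi_t\alpha\to0$ and $B_t\alpha$ converges in $L^2(U)$. In this way $B$ extends to such forms, and it still satisfies (C2). Passing to the limit in (C1) gives
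\begin{equation}\label{homotopy}
 \alpha=dB\alpha+Bd\alpha\qquad\text{for $\alpha\in\cL^j_{\loc}(P\backslash X)$, $j\le k$.}
\end{equation}
In particular, $B\alpha\in\cL_{\loc}(P\backslash X)$ for these $\alpha$.

\begin{prop}\label{contract}
Under either assumption of Theorem~\ref{main}, $E$ is $k$-contractible.
\end{prop}

The hyperbolic case is the subject of Section~\ref{sechyp}. The other case shows the idea.

\begin{proof}[Proof under assumption (2)]
Put $\Phi_t=\vf_t^*$ and $B_t=-\int_0^t\vf_s^*\,i_{\nabla h}\,ds$. Then (C2) is clear. Property (C1) is Cartan's formula, which extends from smooth forms to $\cW$ by local approximation.

The differential of $\vf_t$ preserves $\nabla h$ and its orthogonal complement. On the latter, its singular values satisfy $e^{bt}\ge s_1\ge\dots\ge s_{m-1}\ge e^{at}$ \cite{HI}. The change of variables formula shows that $\vf_t^*$ is bounded on $L^2$, and that on $j$-forms with $j\le m-1$,
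\[
 \|\vf_t^*\|^2\le\sup\frac{(s_1\cdots s_j)^2}{s_1\cdots s_{m-1}}\le e^{(jb-(m-1-j)a)t}.
\]
This decays exponentially for $j\le k$. Since $i_{\nabla h}$ lowers degrees by one, (C3) follows.
\end{proof}

\subsection{Cutoff functions}

Multiplication by a bounded Lipschitz function preserves all our complexes. We use three kinds of cutoff functions, all made from distance functions. Their properties follow, as in Lemma~\ref{shadow}, from the fact that sequences at bounded distance have the same ideal limits.

First, let $U$ be a neighborhood of $\zeta\in X_\iota$. For a sufficiently small neighborhood $U'$ of $\zeta$, the function $\chi=\max\{0,1-d(\cdot,U'\cap X)\}$ equals one near $\zeta$, and the closure of its support lies in $U$.

Second, consider an open covering of $O_c$. Choose a locally finite covering of $O_c$ by the interiors of compact sets $Z_i$, each contained in a member of the given covering. For small $r_i\in(0,1]$, the closure of the support of $\psi_i=\max\{0,1-d(\cdot,Z_i\cap O)/r_i\}$ lies in the same member, and these closures form a locally finite family. The $\psi_i/\sum_j\psi_j$ are then a subordinate partition of unity whose gradients are bounded locally on $O_c$. They need not extend continuously to $\partial O$.

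Third, for a relatively compact open $U\subseteq O_{p,c}$, the function $\eta=\min\{1,d(\cdot,U\cap O_p)\}$ vanishes on $U\cap O_p$ and equals one outside a compact subset of $O_{p,c}$.

\begin{lem}\label{boundary}
If $E$ is $k$-contractible, then $\cL_{\loc}(O)/\cA(O)$ has no cohomology in degrees $\le k$.
\end{lem}

\begin{proof}
Both complexes are the global sections of complexes of sheaves on $O_c$. These sheaves and their quotient $\mathcal Q$ are fine, by the partitions of unity above. Hence $\cL_{\loc}(O)/\cA(O)$ is the complex of global sections of $\mathcal Q$ and computes its hypercohomology. It is therefore enough to show that the stalks of $\mathcal Q$ are exact in degrees $\le k$.

The stalks over $O$ vanish. Over the image of $\zeta\in\Omega$, a cocycle of degree $j\le k$ is represented by a closed, square-integrable form $\alpha$ on $U\cap X$, where $U$ is a neighborhood of $\zeta$, and $\alpha$ is invariant under the finite stabilizer $\Gamma_\zeta$. With $\chi$ as above, $\chi\alpha\in\cL(X)$. Choose $\xi\ne\zeta$ and apply \eqref{homotopy} with $P$ trivial:
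\[
 \chi\alpha=dB(\chi\alpha)+B(d\chi\wedge\alpha).
\]
The last term vanishes near $\zeta$, by (C2) and Lemma~\ref{shadow}(2). Hence $B(\chi\alpha)$ is a square-integrable primitive of $\alpha$ near $\zeta$. Averaging over $\Gamma_\zeta$ makes it invariant.
\end{proof}

\begin{lem}\label{cusps}
If $E$ is $k$-contractible, then $\cL_{\loc}(O)/\cL(O)$ has no cohomology in degrees $\le k$.
\end{lem}

\begin{proof}
Let $\alpha\in\cL^j_{\loc}(O)$ with $j\le k$ and $d\alpha\in L^2$. For each $p$, choose a relatively compact open neighborhood $U_p$ of $C_p$ in $O_{p,c}$. By Lemma~\ref{shadow}(1), there is a cutoff function $\eta_p$ of the third kind which vanishes on $\sh U_p$. Using \eqref{ends}, we regard $\eta_p\alpha$ as an element of $\cL_{\loc}(O_p)$. Since the support of $d\eta_p$ is relatively compact in $O_{p,c}$,
\[
 d(\eta_p\alpha)=d\eta_p\wedge\alpha+\eta_p\,d\alpha\in L^2(O_p).
\]
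Put $\beta_p=B(\eta_p\alpha)$ and $\gamma_p=Bd(\eta_p\alpha)$. Then $\eta_p\alpha=d\beta_p+\gamma_p$ by \eqref{homotopy}, and $\gamma_p\in L^2$ by (C3). Both $\beta_p$ and $\gamma_p$ vanish on $U_p$, by (C2). Hence we may regard them as forms on $O$, with $\beta_p\in\cL_{\loc}(O)$. Now
\[
 \alpha-\sum\nolimits_pd\beta_p=\Big(1-\sum\nolimits_p\eta_p\Big)\alpha+\sum\nolimits_p\gamma_p
\]
is square-integrable, because the support of $1-\sum\eta_p$ is relatively compact in $O_c$. Its differential is $d\alpha\in L^2$, so it belongs to $\cL(O)$.
\end{proof}

The long exact sequences of the two quotients give the comparison we need.

\begin{prop}\label{compare}
If $E$ is $k$-contractible, then both inclusions in \eqref{incl} induce isomorphisms in cohomology in degrees $\le k$ and injections in degree $k+1$.
\end{prop}

\section{The main results}\label{secmain}

\begin{proof}[Proof of Theorem~\ref{main}]
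The displayed isomorphisms follow from Propositions~\ref{contract} and~\ref{compare} and Lemma~\ref{dual}.

Now let $\dim V<\infty$. For a smooth, compactly supported $k$-form $\alpha$ on $X$, \eqref{homotopy} with $P$ trivial gives
\[
 \|\alpha\|^2=\la B\alpha,\delta\alpha\ra+\la Bd\alpha,\alpha\ra
 \le\|B\|\,\|\alpha\|\,(\|\delta\alpha\|+\|d\alpha\|).
\]
Hence $\Delta_k$ has a positive lower bound over $X$. By Theorem~\ref{bp}(1),
\begin{equation}\label{fredholm}
 0\notin\spec_{\ess}(\Delta_k,O).
\end{equation}
Thus $H^k_{(2)}(O,E)\cong\cH^k(O,E)$ is finite-dimensional. The same applies to $E^*\otimes o$, and \eqref{star} yields
\[
 \cH^{m-k}(O,E)\cong\cH^k(O,E^*\otimes o)^*\cong H_{m-k}(\Gamma,\Pi;E^*)^*\cong H^{m-k}(\Gamma,\Pi;E).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hodge}]
Assertion (1) is contained in Theorem~\ref{main}. In (3), the case $F\not\cong F^\theta$ follows from Lemma~\ref{gk}(1) and Proposition~\ref{vz}(4). The case $F\cong F^\theta$ is proved in Appendix~\ref{secodd}.

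For (2), let $m=2q$. Then $E$ and $E^*$ are $(q-1)$-contractible. By \eqref{fredholm} in degree $q-1$, we have $H^q_{(2)}=\cH^q$ for both. By the injectivity statements of Proposition~\ref{compare}, the maps
\[
 H^q_c(O;E^*)\to H^q_{(2)}(O,E^*)\qquad\text{and}\qquad H^q_c(O;E^*)\to H^q(O_c,\partial O;E^*)
\]
have the same kernel $R$, namely the kernel of the map to $H^q(\cL_{\loc}(O))$. The space $H^q_c(O;E^*)\cong H_q(\Gamma;E^*)$ is finite-dimensional and dual to $H^q(\Gamma;E)$. By the first description of $R$ and \eqref{star}, $R$ is the annihilator of the image of $\cH^q(O,E)$ in $H^q(\Gamma;E)$. By the second description and Lemma~\ref{dual}, $R$ is the image of $\bigoplus_pH_q(\Gamma_p;E^*)$. Taking annihilators gives the asserted image.

If the volume is finite, then $\partial O=\emptyset$ and $\cL_{\loc}(O)=\cW(O)$. Injectivity is then part of Proposition~\ref{compare}. If the volume is infinite, then $0\in\spec_{\ess}(\Delta_q,O)$ by Theorem~\ref{bp}(2), because $\cH^q(X,F)\ne0$ \cite{Bo}. The non-zero spectrum of $\Delta_q$ lies in the union of the spectra of $\Delta_{q\pm1}$. These do not accumulate at $0$, by \eqref{fredholm} and the Hodge star. So $0$ is an isolated point of $\spec(\Delta_q,O)$ which lies in the essential spectrum, and hence $\dim\cH^q(O,E)=\infty$. Since $H^q(\Gamma;E)$ is finite-dimensional, the proof is complete.
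\end{proof}

\begin{proof}[Proof of Corollaries~\ref{matsu} and~\ref{vanish}]
Corollary~\ref{matsu} combines Theorem~\ref{hodge}(1) with Lemma~\ref{gk}(1). In all cases of Corollary~\ref{vanish}, we have $m-k<(m-1)/2$. Hence $H_k(\Gamma,\Pi;E)\cong H^{m-k}_{(2)}(O,E)$, where both sides are zero if $k>m$. In the first three cases, this space vanishes by Lemma~\ref{gk}(2) and Proposition~\ref{vz}. In the last case it equals $H^{m-k}_{(2)}(X,\C)$, which vanishes by \eqref{homotopy}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rigid}]
(1) The family $\Pi$ is empty. Poincar\'e duality gives $H^i(\Gamma;E)\cong H_{n-i}(\Gamma;E\otimes w)$, where $w$ is the orientation character of the manifold. Since $H^0(\Gamma;\C)\ne0$, Corollary~\ref{vanish}(2) shows that $n$ is even. Then $n-1$ is odd and greater than $3\ell$. The same corollary now gives $H^1(\Gamma;F\otimes V)=0$ for all $F$ and $V$. For $F=\C$, this is property (T), by the Delorme--Guichardet theorem. For $F=\fg_\C$ and $V=\C$, it implies local rigidity \cite{We}.

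(2) By Corollary~\ref{vanish}(2), we may assume that $k$ is even. By transfer, we may pass to a torsion-free subgroup of finite index. Then $\Gamma$ and the $\Gamma_p$ have finite classifying spaces, so $H_*(\Gamma,\Pi;\cdot)$ is computed by a complex of finitely generated free $\C\Gamma$-modules. Regard its Laplacians $\Delta^c_i=\partial^*\partial+\partial\partial^*$ as matrices over the full group $C^*$-algebra $C^*(\Gamma)$. In a unitary representation, the kernel of $\Delta^c_i$ is the reduced homology in degree $i$.

The numbers $k\pm1$ are odd and greater than $3\ell$. By Corollary~\ref{vanish}(2), the positive elements $\Delta^c_{k\pm1}$ are injective in every unitary representation, and hence they are invertible. Therefore $0$ is not an accumulation point of the spectrum of $\Delta_k^c$, and the projection $e$ onto its kernel is a matrix over $C^*(\Gamma)$. By Corollary~\ref{vanish}(4), $e$ maps to zero over the reduced algebra $C_r^*(\Gamma)$.

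For groups with the Haagerup property, $K_0(C^*(\Gamma))\to K_0(C^*_r(\Gamma))$ is an isomorphism \cite{HK}. Thus $[e]=0$, and $e$ has trace zero in every finite-dimensional unitary representation $V$. This trace is $\dim H_k(\Gamma,\Pi;V)$.
\end{proof}

\section{Contractions of hyperbolic spaces}\label{sechyp}

We now prove Proposition~\ref{contract} for hyperbolic $O$ and $k<(m-1)/2$. In general, $\vf_t^*$ expands some components of a $k$-form in $L^2$. We remove these components by a differential operator which is homotopic to the identity, and we compensate for the loss of derivatives by smoothing.

Fix a model $(\xi,P)$. Let $Q=MAN$ be the stabilizer of $\xi$ in $G$, where $M\subseteq K$. Then $P\subseteq MN$. Identify $S=NA$ with $X$ by $s\mapsto sx_0$, and its Lie algebra $\fs=\fa\oplus\fn$ with $T_{x_0}X$. Let $H\in\fa$ be the unit vector such that $a_tx_0\to\xi$ as $t\to\infty$, where $a_t=\exp tH$. Then $\operatorname{ad}H$ is positive on $\fn$, and we denote its trace by $2\rho$. The flow $\vf_t$ is right translation by $a_{-t}$.

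Let $\kappa$ be the natural representation of $Q$ on $W=\Lambda^*\fs^*\otimes F$. Then $\kappa(M)$ is unitary and $\kappa_*(H)$ is self-adjoint. We call the eigenvalues of $\kappa_*(H)$ \emph{weights}.

\begin{lem}\label{weights}
If $j<(m-1)/2$, then every weight $\omega$ of $H$ on $H^j(\fn,F)$ satisfies $\omega+\rho>0$.
\end{lem}

\begin{proof}
Choose a $\theta$-stable Cartan subalgebra containing $\fa$ and a positive system containing the $m-1$ roots of $\fn_\C$. Let $\lambda$ be the highest weight of $F$ and $\rho_\fg$ the half sum of the positive roots, so that $\rho_\fg(H)=\rho$. By Kostant's theorem \cite{Ko},
\begin{equation}\label{kostant}
 \omega+\rho=\mu(H),
\end{equation}
where $\mu$ lies in the Weyl group orbit of $\lambda+\rho_\fg$ and $\la\mu,\beta\ra<0$ for exactly $j$ roots $\beta$ of $\fn_\C$.

The involution $\beta\mapsto-\theta\beta$ permutes these $m-1$ roots, and $\la\mu,\beta\ra+\la\mu,-\theta\beta\ra$ is a positive multiple of $\mu(H)$. Neither summand is zero, since $\mu$ is regular. If $\mu(H)\le0$, then each orbit of the involution contains a root $\beta$ with $\la\mu,\beta\ra<0$. This forces $j\ge(m-1)/2$.
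\end{proof}

\subsection{Forms as functions}

To a form $\alpha$ on $X$, attach the function
\[
 u\colon Q\to W\otimes V,\qquad u(g)=\tau(g)^{-1}(g^*\alpha)_{x_0}.
\]
Then $\alpha$ is $P$-invariant if and only if $u(\gamma g)=\gamma u(g)$ for all $\gamma\in P$, where $\gamma$ acts on the factor $V$ only. We work on the space of all functions with this property. On it, $Q$ acts by
\[
 (R(s)u)(g)=\kappa(s)u(gs).
\]
The forms on $P\backslash X$ are the vectors fixed by $R(M)$. Hence operators which commute with $R(M)$ act on forms. The $L^2$-norm of a form is that of $u$ on $P\backslash Q$ with respect to a left Haar measure of $Q$.

The operators $R(s)$ are bounded on $L^2(P\backslash Q)$, locally uniformly in $s$. Put $R_t=R(a_{-t})$, which acts on forms as $\vf_t^*$. The left Haar measure of $S$ at $na_t$ is $e^{-2\rho t}\,dn\,dt$. Therefore
\begin{equation}\label{scale}
 \|R_tu\|=e^{-(\omega+\rho)t}\|u\|\qquad\text{if $u$ takes values of weight $\omega$.}
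\end{equation}
Note that this does not depend on $P$ or $V$.

Let $e_0=H,e_1,\dots,e_{m-1}$ be an orthonormal basis of $\fs$ consisting of eigenvectors of $\operatorname{ad}H$. Write $\ve^i$ for exterior multiplication by the dual basis and $\partial_i$ for the derivative along the left-invariant field $e_i$. The exterior differential is the Lie algebra differential of $\fs$,
\[
 d=\ve^0R_*(H)+d_0+d_1,\qquad d_1=\sum\nolimits_{i\ge1}\ve^i\partial_i .
\]
Here $d_0\in\End W$ is the differential of $\Lambda^*\fn^*\otimes F$, extended to $W$ so as to anticommute with $\ve^0$. This formula defines $d$ on all our functions. The operator $d$ commutes with $R(Q)$, and Cartan's formula $R_*(Y)=di_Y+i_Yd$ holds for $Y\in\fs$. By a \emph{differential operator} we mean an element of the algebra generated by $\End W$ and the $\partial_i$.

\subsection{Removing the expanding components}

Let $d_0^*$ be the adjoint of $d_0$ on $W$. It commutes with $R(MA)$ and anticommutes with $\ve^0$. Hence
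\[
 \square:=dd_0^*+d_0^*d=\square_0+\square_1,\qquad\square_i=d_id_0^*+d_0^*d_i .
\]
The operator $\square$ commutes with $d$. The endomorphism $\square_0$ is self-adjoint and preserves weights, and its kernel is $\Lambda^*\fa^*\otimes H^*(\fn,F)$. The operator $\square_1$ strictly lowers weights, since the $\ve^i$ with $i\ge1$ do. All three preserve degrees and commute with $R(MA)$.

Let $f_0$ be a polynomial with $f_0(0)=1$ which vanishes at the non-zero eigenvalues of $\square_0$. Then
\[
 D:=f_0(\square)=D_0+D_1,
\]
where $D_0=f_0(\square_0)$ is the orthogonal projection onto $\ker\square_0$, and $D_1$ is a differential operator which strictly lowers weights. Let $\nu$ be the number of distinct weights of $W$. Then $D_1^\nu=0$, and a telescoping sum gives
\begin{equation}\label{factor}
 D^\nu=\sum_{i=0}^{\nu-1}D_1^i\,D_0\,D^{\nu-1-i}.
\end{equation}
Write $1-f_0(x)^\nu=xf_1(x)$, and put $J_1=d_0^*f_1(\square)$. Then $D^\nu$ commutes with $d$, and
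\begin{equation}\label{hom1}
 1-D^\nu=dJ_1+J_1d .
\end{equation}
In degree $j$, the image of $D_0$ is $H^j(\fn,F)\oplus\ve^0H^{j-1}(\fn,F)$. By Lemma~\ref{weights} and \eqref{scale}, there is a $c>0$ with
\begin{equation}\label{decay}
 \|R_tD_0\|\le e^{-ct}\qquad\text{in degrees $\le k$, for $t\ge0$.}
\end{equation}

\subsection{Smoothing}

Let $\psi$ be a smooth, $\operatorname{Ad}(M)$-invariant function on $\fs$ with integral one and compact support in $\{|Y|<1/2\}$. Put
\[
 T=\int_\fs\psi(Y)R(\exp Y)\,dY,\qquad
 J_2=-\int_\fs\int_0^1\psi(Y)R(\exp sY)\,i_Y\,ds\,dY .
\]
These operators are bounded on $L^2$, commute with $R(M)$, and move supports by less than $1/2$. Moreover, $T$ commutes with $d$, and Cartan's formula gives
\begin{equation}\label{hom2}
 1-T=dJ_2+J_2d .
\end{equation}
The map $\exp\colon\fs\to S$ is a diffeomorphism. Hence, for any differential operator $L$, both $LT$ and $TL$ are right convolutions with smooth, compactly supported functions $S\to\End W$. In particular, they are bounded on $L^2(P\backslash Q)$.

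\begin{proof}[Proof of Proposition~\ref{contract} under assumption (1)]
Define
\[
 \Phi_t=TR_tD^\nu T,\qquad
 B_t=J_2(1+T)+TJ_1T+\int_0^tTR_sD^\nu i_HT\,ds .
\]
These operators commute with $R(M)$ and thus act on forms on $P\backslash X$. By \eqref{hom2}, \eqref{hom1}, and Cartan's formula for $H$, the anticommutators of $d$ with the three terms of $B_t$ are
\[
 1-T^2,\qquad T^2-TD^\nu T,\qquad TD^\nu T-\Phi_t .
\]
Adding them gives (C1). Property (C2) holds because differential operators are local, $T$ and $J_2$ move supports by less than $1/2$, and $R_s=\vf_s^*$.

Since $R_t$ commutes with $D_1$, \eqref{factor} gives
\begin{equation}\label{three}
 \Phi_t=\sum_{i=0}^{\nu-1}(TD_1^i)\,(R_tD_0)\,(D^{\nu-1-i}T).
\end{equation}
The outer factors are bounded and independent of $t$. By \eqref{decay}, $\|\Phi_t\|=O(e^{-ct})$ in degrees $\le k$. The integrand of $B_t$ has the same decomposition, with last factors $D^{\nu-1-i}i_HT$. These lower degrees by one, so the norm of the integrand is $O(e^{-cs})$ in degrees $\le k+1$. This proves (C3).
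\end{proof}

The argument applies without change to a totally geodesic real hyperbolic subspace $X'\subseteq X$ of dimension at least two, provided that $X'$ is $P$-invariant and has $\xi$ as an ideal point. The range is then $k<(\dim X'-1)/2$. To see this, choose $x_0\in X'$ and replace $Q$ by its subgroup which preserves $X'$. Lemma~\ref{weights} is applied to the irreducible constituents of $F$ under the Lie algebra generated by the transvections of $X'$.

\appendix

\section{The middle degrees in odd dimensions}\label{secodd}

We prove the remaining case of Theorem~\ref{hodge}(3). Thus $X$ is the real hyperbolic space of dimension $m=2q+1$, we have $F\cong F^\theta$, and $\dim V<\infty$. We use the operators of Section~\ref{sechyp} with $k=q-1$, so that $B$ is defined in degrees $\le q$.

The root system is of type $D_{q+1}$, and $F\cong F^\theta$ means that the last coordinate of $\lambda$ is zero. For $j=q$, the number $\mu(H)$ in \eqref{kostant} is plus or minus this coordinate. Hence
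\begin{equation}\label{critical}
 \omega+\rho=0\qquad\text{on $H^q(\fn,F)$.}
\end{equation}
By \eqref{scale} and \eqref{three}, the $\Phi_t$ are uniformly bounded in degree $q$.

\begin{lem}\label{closed}
Let $(\xi,P)$ be a model and $U$ an open subset of $P\backslash(X_c\setminus\{\xi\})$. If $\alpha\in\cL^q_{\loc}(P\backslash X)$ is closed on $\sh U$, then $\alpha=dB\alpha$ on $U$.
\end{lem}

\begin{proof}
We may assume that $U$ is relatively compact. By (C1) and (C2), $\alpha-\Phi_t\alpha=dB_t\alpha$ on $U$. The restriction of $\Phi_t\alpha$ to $U$ depends only on the restriction of $\alpha$ to $\sh U\cap\{h\ge t+\inf_Uh-1\}$. The $L^2$-norm of the latter tends to zero as $t\to\infty$. Hence $\Phi_t\alpha\to0$ in $L^2(U)$, while $B_t\alpha\to B\alpha$ there.
\end{proof}

With Lemma~\ref{closed} in place of \eqref{homotopy}, the proof of Lemma~\ref{boundary} extends to degree $q$. Together with Proposition~\ref{compare} and \eqref{fredholm} in degree $q-1$, this gives
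\[
 \cH^q(O,E)\cong H^q_{(2)}(O,E)\hookrightarrow H^q(\cL_{\loc}(O))\cong H^q(\cA(O))=H^q(O_c,\partial O;E).
\]
It remains to determine the image.

\begin{lem}\label{necessary}
A closed, square-integrable $q$-form on $O$ has zero class in $H^q(\Gamma_p;E)$ for each $p$ of maximal rank.
\end{lem}

\begin{proof}
By Bieberbach's theorem, $P_0=\Gamma_p\cap N$ is a lattice in $N\cong\R^{2q}$ of finite index in $\Gamma_p$. It suffices to show that the class restricts to zero on $P_0$. Under $P_0$, $V$ splits into characters. The non-trivial ones contribute no cohomology, since $P_0$ acts unipotently on $F$. We may therefore take $V=\C$.

By van Est's theorem, averaging over $P_0\backslash N$ identifies $H^q(P_0;F)$ with $H^q(\fn,F)$. Let $u$ be the function attached to the form. For all large $t$, the class $z$ of the form is the component in $H^q(\fn,F)$ of the average of $\kappa(a_t)u(na_t)$ over $n$. By \eqref{critical},
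\[
 |z|^2\le\mathrm{const}\cdot e^{-2\rho t}\int_{P_0\backslash N}|u(na_t)|^2\,dn .
\]
The right hand side is integrable in $t$ near $\infty$, because the form is square-integrable over the cusp. Hence $z=0$.
\end{proof}

\begin{lem}\label{primitive}
Suppose that $p$ does not have maximal rank, and let $t\in\R$. Then each class in $H^{q+1}_c(O_p;E)$ has a compactly supported representative of the form $d\alpha'$, where $\alpha'\in\cL^q(O_p)$ is supported in $\{h<t\}$.
\end{lem}

\begin{proof}
By Bieberbach's theorem, $\Gamma_p$ preserves an affine subspace of a horosphere of some dimension $r$ with $1\le r<2q$. Hence it preserves a totally geodesic subspace $X'$ of dimension $r+1$ which has $p$ as an ideal point. Let $O'=\Gamma_p\backslash X'$, and let $E'$ be the twist of $E$ by the orientation character of the normal bundle of $X'$.

This normal bundle is flat. Choose a rotationally symmetric Thom form supported in $U_1(X')$. Pull-back under the nearest point projection, followed by multiplication with this form, is a chain map from $E'$-valued forms on $O'$ to $E$-valued forms on $O_p$. It is bounded on $L^2$ and induces an isomorphism $H_c^{r+1-q}(O';E')\cong H_c^{q+1}(O_p;E)$. It therefore suffices to prove the analogous assertion for $O'$ in degree $r+1-q$, for arbitrary $t$.

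After pushing with the flow, we may represent a given class by a smooth form $\psi$ with compact support in $\{h<t-2\}$. Then $\alpha_0=-\int_0^\infty\vf_s^*\,i_{\nabla h}\psi\,ds$ is a smooth primitive of $\psi$ which vanishes on $\{h\ge t-2\}$. In particular, $\alpha_0\in\cL_{\loc}(O')$. Its degree is
\[
 r-q<r/2=(\dim X'-1)/2 .
\]
By the last paragraph of Section~\ref{sechyp}, \eqref{homotopy} applies to $\alpha_0$ on $O'$. Differentiating it gives $\psi=dB\psi$. The form $B\psi$ is square-integrable by (C3) and supported in $\{h<t\}$ by (C2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hodge}(3) for $F\cong F^\theta$]
By Lemma~\ref{necessary}, the image of $\cH^q(O,E)$ lies in the asserted kernel. Conversely, let $\alpha\in\cA^q(O)$ be closed, with zero class at the cusps of maximal rank. We change $\alpha$ by elements of $d\cL_{\loc}(O)$, one end at a time, until it is square-integrable.

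Along an end of maximal rank, $\alpha$ is exact. Cutting off a primitive, we make $\alpha$ vanish far out in that end.

For any other end, let $U_p$ be as in the proof of Lemma~\ref{cusps}. Choose a compact set $C'=Z'\times[t',\infty]$ in $O_{p,c}$ which contains $\sh U_p$, and a cutoff function $\eta$ of the third kind which vanishes near $C'$. Since $\alpha$ vanishes near $\partial O$, the form $d(\eta\alpha)=d\eta\wedge\alpha$ has compact support in $O_p\setminus C'$. The inclusion of this set into $O_p$ is a homotopy equivalence. By Poincar\'e duality, it induces an isomorphism on $H^*_c$. Lemma~\ref{primitive} therefore gives
\[
 d(\eta\alpha)=d\alpha'+d\gamma,
\]
where $\alpha'\in\cL^q(O_p)$, the form $\gamma$ has compact support, and both vanish on $C'$.

The form $\eta\alpha-\alpha'-\gamma\in\cL^q_{\loc}(O_p)$ is closed and vanishes on $\sh U_p$. By Lemma~\ref{closed} and (C2), it equals $d\beta$ for some $\beta\in\cL_{\loc}(O_p)$ which vanishes on $U_p$. We regard $\beta$ as a form on $O$. Then $\alpha-d\beta=(1-\eta)\alpha+\alpha'+\gamma$ is square-integrable along the given end. This proves the formula for $\cH^q(O,E)$.

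Under Lemma~\ref{dual} and Poincar\'e duality on the compact cross sections $\Sigma_p$, restriction to the cusps of maximal rank becomes the boundary map in homology. Applying the formula just proved to $E^*$, we get
\[
 \cH^q(O,E^*)\cong\ker\Big(H_{q+1}(\Gamma,\Pi;E^*)\to\bigoplus\nolimits_{\max}H_q(\Gamma_p;E^*)\Big).
\]
These spaces are finite-dimensional. Dualizing and using \eqref{star} gives the formula for $\cH^{q+1}(O,E)$.
\end{proof}

\end{document}
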